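\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\ep{\epsilon}
\def\Lie{{\mathcal L}}

\begin{document}
\title[Stable and contact type energy levels]{Stable and contact type energy levels at and below the Ma\~n\'e critical value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed manifold of dimension at least two carries an exact magnetic system whose Ma\~n\'e critical hypersurface is stable. We also disprove the contact type conjecture on every closed manifold of dimension at least three. In dimension at least four, all the regular energy levels of our counterexamples are of restricted contact type, except the critical one.
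\end{abstract}

\maketitle

\section{Introduction}

Consider a closed connected manifold $M$ with a Riemannian metric $g$ and a 1-form $\theta$. The associated \emph{magnetic Hamiltonian} is the Tonelli Hamiltonian
\[H(x,p)=\tfrac12|p+\theta_x|^2\]
on $T^*M$. Every $k>0$ is a regular value, and $\Sigma_k:=H^{-1}(k)$ meets every fibre. The Ma\~n\'e critical value of the universal covering $\widetilde M$ and the strict critical value are
\[c_u=\inf_{u\in C^\infty(\widetilde M)}\ \sup_{\widetilde M}\tfrac12|du+\widetilde\theta|^2,\qquad
c_0=\inf_{\omega}\ \max_M\tfrac12|\omega+\theta|^2,\]
where $\widetilde\theta$ is the lift of $\theta$ and $\omega$ ranges over the closed 1-forms on $M$. If $\theta$ is not closed, then $0<c_u\le c_0$.

Write $\xi$ for the Liouville form and $X_H$ for the Hamiltonian vector field. The level $\Sigma_k$ is \emph{stable} if it carries a 1-form $\lambda$ with
\[\lambda(X_H)\neq0\ \text{ everywhere},\qquad i_{X_H}d\lambda=0.\]
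It is of \emph{contact type} if $\lambda$ can be chosen to be a primitive of $d\xi|_{\Sigma_k}$. It is of \emph{restricted contact type} if, moreover, $\lambda$ extends to a primitive of $d\xi$ on $T^*M$.

Levels above $c_0$ are of restricted contact type \cite{CIPP}. For $M\ne\T^2$, levels in $[c_u,c_0]$ are not of contact type (see \cite[Theorem B.1]{Co} and also \cite{PS}). This leaves two questions, both raised by Macarini and Paternain in \cite{MP}.

The first is whether a critical level can be stable when $M\neq\T^2$. The main theorem of \cite{MP} gives a criterion for instability, and it produces Tonelli Hamiltonians on $\T^n$, $n\geq2$, whose critical level is stable. These are obtained by repeatedly suspending a two-dimensional example from \cite{CMP}, and each suspension adds a circle factor to $M$. To our knowledge, tori have remained the only known examples.

The second question concerns the levels below $c_u$. The \emph{contact type conjecture} (see \cite{MP}, \cite[Section 4]{Ab} and \cite[Conjecture 1]{DMS}) asserts that $\Sigma_k$ is never of contact type for $0<k<c_u$. It is true for surfaces \cite{CMP} and for several homogeneous systems \cite{CFP}. Deschamps, Maier and Stalljohann \cite{DMS} recently verified it for an infinite-dimensional family of systems on every closed manifold.

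We determine the manifolds on which each of the two phenomena occurs.

\medskip

\noindent{\bf Theorem.} {\it Let $M$ be a closed connected manifold of dimension $n\ge2$ and let $0<\ep<1$.
\begin{enumerate}
\item There is a magnetic Hamiltonian on $T^*M$ with $c_u=c_0=1/2$ such that $\Sigma_k$ is stable for every $k\geq\ep c_u$. In particular, the critical hypersurface is stable.
\item Suppose that $n\geq4$, or that $M=\Gamma\backslash G$, where $G$ is $\mathbf{Sol}$ or $\widetilde{SL}(2,\R)$ and $\Gamma$ is a cocompact lattice. Then there is a magnetic Hamiltonian on $T^*M$ with $c_u=c_0=1/2$ such that $\Sigma_k$ is of restricted contact type for every positive $k\ne1/2$, while $\Sigma_{1/2}$ is not stable.
\item If $n=3$, there is a magnetic Hamiltonian on $T^*M$ with $c_u>0$ such that $\Sigma_k$ is of restricted contact type for every $k\in(0,(1-\ep)c_u]$.
\end{enumerate}}

\medskip

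The restrictions on the dimension are sharp. On the circle every 1-form is closed, so $c_u=c_0=0$, and on surfaces the conjecture holds. Thus the contact type conjecture is true on a closed manifold if and only if its dimension is at most two. The range of energies in (2) is also the largest possible. We do not know whether $\ep$ can be taken to be zero in (1), or in (3) for an arbitrary 3-manifold.

The simplest counterexample to the conjecture is the Hamiltonian on a quotient of $\mathbf{Sol}$ whose critical level is shown to be unstable in \cite[Section 3.1]{MP}. Formula \eqref{eq:explicit} below gives a contact form for all its subcritical levels at once.

The proof rests on two criteria. The first, Proposition \ref{prop:stable}, says that a totally geodesic hypersurface with a suitable collar supplies a 1-form which can be added to $\xi$ to compensate for any negative action near the hypersurface. We build this form by interpolating with a function of a first integral, a device also used in \cite[Proposition 2.3]{MP} and \cite{CV}. The second, Proposition \ref{prop:contact}, gives the contact type property when some flow on $M$ expands $\theta$ at least as fast as it expands the metric. Algebraic Anosov flows do this. They also underlie the Liouville domains of McDuff \cite{McD2}, Geiges \cite{Ge} and Mitsumatsu \cite{Mit}, which suggested the mechanism. We then place such a flow inside a ball of $M$. In dimension three this requires a version of Smale's derived-from-Anosov construction \cite{Sm}.

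\section{Preliminary results}

Let $\pi:T^*M\to M$ be the projection and let $v=(p+\theta_x)^\sharp$ be the velocity. Then $d\pi(X_H)=v$, $H=\frac12|v|^2$ and
\begin{equation}\label{eq:action}
\xi(X_H)=|v|^2-\theta(v).
\end{equation}
Orbits project to solutions of the Euler--Lagrange equation of $L=\frac12|v|^2-\theta(v)$. Where $d\theta=0$ these are geodesics.

We shall compute critical values with the following standard estimate.

\begin{Lemma}\label{lemma:crit}
For every contractible piecewise smooth loop $\gamma$ of length $\ell(\gamma)>0$,
\[\frac12\left(\frac1{\ell(\gamma)}\int_\gamma\theta\right)^2\le c_u\le c_0\le\frac12\max_M|\theta|^2.\]
\end{Lemma}

\begin{proof}
The loop lifts to a loop in $\widetilde M$, so $|\int_\gamma\theta|\le\ell(\gamma)\sup|du+\widetilde\theta|$ for every $u\in C^\infty(\widetilde M)$. The second inequality holds because closed forms lift to exact ones. For the third take $\omega=0$.
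\end{proof}

Call a closed hypersurface $N\subset M$ a \emph{round neck} if it has a collar $N\times(-\frac12,\frac12)$, with second coordinate $s$, on which
\[g=ds^2+\cos^2\!s\;g_N\qquad\text{and}\qquad d\theta=0.\]
Here $g_N$ is any metric on $N$.

\begin{Lemma}\label{lemma:neck}
Let $N$ be a round neck and $k>0$. There is a 1-form $\eta$ on $\Sigma_k$ such that $i_{X_H}d\eta=0$ and $\eta(X_H)\geq0$ everywhere, and $\eta(X_H)>0$ at every point lying over $N$.
\end{Lemma}

\begin{proof}
Put $r=\sqrt{2k}$. We first work on the part of $\Sigma_k$ over the collar. There the form $\alpha=(\xi+\pi^*\theta)/r$ satisfies $\alpha(X_H)=r$ and $i_{X_H}d\alpha=0$.

The function $h=\sin s$ has Hessian
\[-\sin s\,ds^2-\sin s\cos^2\!s\;g_N=-hg.\]
Hence, setting $w=dh(v)/r$, we have $\dot h=rw$ and $\dot w=-rh$ along orbits. It follows that $J=h^2+w^2$ is a first integral. Also $J\le1$, because $|dh|=\cos s$. Where $J>0$, define $\psi\in\R/2\pi\Z$ by
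\[h=\sqrt J\sin\psi,\qquad w=\sqrt J\cos\psi.\]
Then $d\psi(X_H)=r$.

Take a smooth function $\beta\geq0$ on $\R/2\pi\Z$ with mean value one, supported in $\{|\sin\psi|\le1/4\}$ and positive at $0$ and $\pi$. Let $B$ be a periodic primitive of $\beta-1$. Take a smooth $\chi:\R\to[0,1]$ which vanishes near $0$ and equals $1$ on $[1/16,\infty)$. Set
\[\eta=\chi(J)\,d\psi+(1-\chi(J))\,\alpha+d\big(\chi(J)B(\psi)\big).\]
We have
\[d\eta=\chi'(J)\,dJ\wedge(d\psi-\alpha)+(1-\chi(J))\,d\alpha.\]
Both $dJ$ and $d\psi-\alpha$ vanish on $X_H$, so $i_{X_H}d\eta=0$. Moreover,
\[\eta(X_H)=r\big(1-\chi(J)+\chi(J)\beta(\psi)\big)\geq0.\]
Over $N$, either $J=0$ or $\sin\psi=0$, and in both cases this expression is positive.

Finally, where $|h|>1/4$ we have $J>1/16$ and $|\sin\psi|\geq|h|>1/4$, so $\eta=\beta(\psi)\,d\psi=0$. Since $\sin\frac12>\frac14$, the form $\eta$ extends by zero to all of $\Sigma_k$.
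\end{proof}

\begin{Proposition}\label{prop:stable}
Let $N$ be a round neck. Suppose that there are $\rho>0$ and $u\in C^\infty(M\setminus N)$ with $|\theta-du|\le\rho$ on $M\setminus N$. Then $\Sigma_k$ is stable for every $k>\rho^2/2$.
\end{Proposition}

\begin{proof}
Take $\eta$ from Lemma \ref{lemma:neck}. By compactness, $\eta(X_H)>0$ over some closed neighbourhood $V$ of $N$. Choose $\bar u\in C^\infty(M)$ equal to $u$ outside $V$, and set
\[\lambda=\xi+\pi^*d\bar u+C\eta,\qquad C>0.\]
Clearly $i_{X_H}d\lambda=0$ on $\Sigma_k$. Over $M\setminus V$, equation \eqref{eq:action} gives
\[\lambda(X_H)\geq|v|^2-(\theta-du)(v)\geq|v|(|v|-\rho)>0.\]
Over $V$ we have $\lambda(X_H)>0$ once $C$ is large.
\end{proof}

We turn to the contact type property. To a vector field $Z$ on $M$ we associate a function on $T^*M$ and a field of quadratic forms on $M$:
\[P(x,p)=p(Z(x)),\qquad Q=g-\tfrac12\Lie_Zg.\]

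\begin{Lemma}\label{lemma:virial}
If $\Lie_Z\theta=\theta$, then $(\xi-dP)(X_H)=Q(v)$.
\end{Lemma}

\begin{proof}
In local coordinates, the Euler--Lagrange equation gives
\[X_H(P)=\frac{\partial L}{\partial x^i}Z^i+\frac{\partial L}{\partial v^i}\frac{\partial Z^i}{\partial x^j}v^j=\tfrac12(\Lie_Zg)(v,v)-(\Lie_Z\theta)(v).\]
Subtract this from \eqref{eq:action}.
\end{proof}

\begin{Proposition}\label{prop:contact}
Suppose there is a vector field $Z$ on $M$ such that:
\begin{itemize}
\item $\Lie_Z\theta=\theta$ and $\theta(Z)=0$;
\item $Q\geq0$;
\item $Q(v)=0$ implies $g(v,Z)=0$ and $|\theta(v)|=|v|$.
\end{itemize}
Then $\Sigma_k$ is of restricted contact type for every positive $k\neq1/2$.
\end{Proposition}

\begin{proof}
Let $\mu$ be an invariant probability measure on $\Sigma_k$. By Lemma \ref{lemma:virial},
\[\int\xi(X_H)\,d\mu=\int Q(v)\,d\mu\geq0.\]
Suppose equality holds. Then $Q(v)=0$ on the support of $\mu$, and hence $P=g(v,Z)-\theta(Z)=0$ there. The support is invariant, so $X_H(P)$ vanishes on it as well. Lemma \ref{lemma:virial} and \eqref{eq:action} now give $|v|^2=\theta(v)$ on the support. As $|\theta(v)|=|v|\neq0$, we get $|v|=1$, contrary to $k\ne1/2$.

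Thus $a:=\xi(X_H)$ has positive integral for every invariant probability measure on $\Sigma_k$. We finish with the usual averaging argument (cf.\ \cite{Su,McD1}). Let $\phi_t$ be the flow and put $a_T=\frac1T\int_0^Ta\circ\phi_t\,dt$. For some $T$ we have $a_T>0$ on all of $\Sigma_k$. Otherwise a weak limit of measures carried by longer and longer orbit segments would be an invariant probability measure with $\int a\,d\mu\le0$. The smooth function
\[f=\frac1T\int_0^T(T-t)\,a\circ\phi_t\,dt\]
satisfies $X_H(f)=a_T-a$. After extending $f$ to $T^*M$, the form $\xi+df$ is the required primitive.
\end{proof}

\section{Proof of the theorem}

\subsection{Stable critical levels}

We prove (1). As in \cite[Example 5.1]{CMP} and \cite{DMS}, the critical value will be fixed by a contractible loop along which $|\theta|$ is maximal. We make this loop cross a round neck twice.

Fix $0<\rho<\sqrt\ep$. Inside an open ball of $M$ take a standard sphere $N=S^{n-1}$ with a collar $N\times(-1,1)$. Let $M_\pm$ be the component of $M\setminus N$ containing $\{\pm s>0\}$. Let $g_1$ be the unit round metric of $N$ and let $\varphi:N\to[-1,1]$ be the height function. Thus $|d\varphi|^2_{g_1}=1-\varphi^2$, and $\varphi=\pm1$ at the poles $y_\pm$.

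Choose an embedded loop $\gamma:\R/12\Z\to M$, contained in the ball, such that
\[\gamma(t)=(y_+,t),\qquad\gamma(6+t)=(y_-,-t)\qquad\text{for }|t|<1,\]
and which does not meet the collar elsewhere. Next choose $u\in C^\infty(M\setminus N)$ with
\begin{gather*}
u=(s\mp3)\varphi\quad\text{on }M_\pm\cap\{|s|\le3/4\},\\
u(\gamma(t))=t-3\ \text{ for }0<t<6,\qquad u(\gamma(t))=t-9\ \text{ for }6<t<12.
\end{gather*}
The formulas agree along $\gamma$ throughout the collar, so a partition of unity produces such a function.

Let $\kappa:\R\to[0,1]$ be smooth, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-\frac34,\frac34)$. Define
\[\theta=du\pm3\kappa(s)\,d\varphi\qquad\text{on }M_\pm.\]
For $|s|\le\frac12$ this equals $d(s\varphi)$. Hence $\theta$ extends smoothly across $N$ and is closed for $|s|\le\frac12$. Since $d\varphi$ vanishes at the poles, $\theta(\dot\gamma)=1$.

We now look for a metric with the following properties:
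\begin{equation}\label{eq:three}
|\theta|\le1,\qquad|\theta-du|\le\rho\ \text{ off }N,\qquad\theta^\sharp=\dot\gamma\ \text{ along }\gamma.
\end{equation}
These are convex conditions on the dual metric, so local solutions can be patched. Put $S=N\times\operatorname{supp}\kappa$ and cover $M$ by three open sets.

On $V_0=N\times(-\frac34,\frac34)$ use $ds^2+R^2\cos^2\!s\;g_1$, where $R\geq\max(6,6/\rho)$. Here $\cos s>\frac12$, and $\theta=\varphi\,ds+m(s)\,d\varphi$ with $|m|\le3$. Therefore
\[|\theta|^2\le\varphi^2+\frac{36}{R^2}(1-\varphi^2)\le1,\qquad|\theta-du|\le\frac6R\le\rho.\]
Along $\gamma$ we have $\theta^\sharp=\pm\partial_s=\dot\gamma$.

Outside $S$ we have $\theta=du$, so the second condition is automatic. Let $V_1\subset M\setminus S$ be a neighbourhood of $\gamma\setminus S$ on which $\theta\neq0$. On $V_1$ take a metric for which $\dot\gamma$ is orthogonal to $\ker\theta$, and rescale it conformally so that $|\theta|=1$. On $V_2=M\setminus(S\cup\gamma)$ use a large multiple of any metric on $M$.

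Patching the three dual metrics with a partition of unity gives a metric satisfying \eqref{eq:three}. It coincides with the first metric for $|s|\le\frac12$, so $N$ is a round neck. By \eqref{eq:three}, $|\dot\gamma|^2=\theta(\dot\gamma)=1$, and Lemma \ref{lemma:crit} gives $c_u=c_0=1/2$. Proposition \ref{prop:stable} shows that $\Sigma_k$ is stable for all $k>\rho^2/2$, and in particular for $k\geq\ep/2$. \qed

\subsection{Homogeneous examples}\label{sub:hom}

Let $G$ be $\mathbf{Sol}$ or $\widetilde{SL}(2,\R)$, and let $N_0=\Gamma\backslash G$ be a compact quotient. Both Lie algebras have a basis $E_+,E_-,Z_0$ with
\[[Z_0,E_\pm]=\mp E_\pm.\]
We regard these as vector fields on $N_0$. They preserve the Haar volume, since $G$ is unimodular. The dual coframe $\theta_+,\theta_-,\theta_0$ satisfies
\[\Lie_{Z_0}\theta_\pm=\pm\theta_\pm,\qquad\Lie_{Z_0}\theta_0=0.\]

We prove (2) for $M=N_0$, taking
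\[g=g_0:=\theta_+^2+\theta_-^2+\theta_0^2,\qquad\theta=\theta_+,\qquad Z=Z_0.\]
Then $Q=2\theta_-^2+\theta_0^2$, whose null vectors are the multiples of $E_+$. By Proposition \ref{prop:contact}, every level with $0<k\ne1/2$ is of restricted contact type.

To find the critical values, fix $q\in N_0$. Define $\Phi:\R^2\to N_0$ by flowing from $q$ for time $x$ along $E_+$ and then for time $z$ along $Z_0$. We have
\[\Phi^*\theta_+=e^zdx,\qquad\Phi^*g_0=e^{2z}dx^2+dz^2.\]
The image of the boundary of $[0,1]\times[0,T]$ is a contractible loop $\gamma_T$ with
\begin{equation}\label{eq:loops}
\Big|\int_{\gamma_T}\theta_+\Big|=e^T-1,\qquad\ell(\gamma_T)=e^T+1+2T.
\end{equation}
Letting $T\to\infty$ in Lemma \ref{lemma:crit}, we obtain $c_u=c_0=1/2$.

The zero section is an invariant submanifold of $\Sigma_{1/2}$, on which $X_H=E_+$. A stabilizing form would restrict to a 1-form $\lambda$ on $N_0$ with $f:=\lambda(E_+)$ nowhere zero and
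\begin{equation}\label{eq:unstable}
0=d\lambda(Z_0,E_+)=Z_0(f)-E_+(\lambda(Z_0))+f.
\end{equation}
Integrating against the Haar volume gives $\int f=0$, which is impossible. Hence $\Sigma_{1/2}$ is not stable. \qed

\medskip

For $\mathbf{Sol}$ the contact form can be written down, and we shall need the computation later. In suitable coordinates,
\[\theta_+=e^zdx,\qquad\theta_-=e^{-z}dy,\qquad\theta_0=dz,\qquad Z_0=\partial_z.\]
Replacing $z$ by $-z$ gives the system of \cite[Section 3.1]{MP}. Put $w_\pm=\theta_\pm(v)$ and $w_0=\theta_0(v)$. The conservation of $p_x=e^z(w_+-1)$ and the Euler--Lagrange equation for $z$ read
\[\dot w_+=(1-w_+)w_0,\qquad\dot w_0=-(1-w_+)w_+-w_-^2.\]
Hence $F_0:=-w_+w_0$ satisfies
\begin{equation}\label{eq:F}
X_H(F_0)=(1-w_+)(w_+^2-w_0^2)+w_+w_-^2.
\end{equation}
Together with Lemma \ref{lemma:virial}, this yields
\begin{equation}\label{eq:explicit}
\big(\xi-dp_z+\tfrac12dF_0\big)(X_H)=\tfrac12\big[(1-w_+)w_+^2+(4+w_+)w_-^2+(1+w_+)w_0^2\big].
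\end{equation}
The right-hand side is positive whenever $0<|v|<1$.

\subsection{Manifolds of dimension at least four}

We complete the proof of (2). We need one of the manifolds $N_0$ to embed in $\R^4$, and the Brieskorn sphere $\Sigma(2,5,7)$ does. Indeed, Milnor \cite{Mi} proved that $\Sigma(p,q,r)$ is diffeomorphic to a quotient $\Gamma\backslash\widetilde{SL}(2,\R)$ whenever $1/p+1/q+1/r<1$. Akbulut and Kirby \cite{AK} proved that $\Sigma(2,5,7)$ bounds a Mazur manifold, and the double of that manifold is diffeomorphic to $S^4$ \cite{Ma,AK}.

Fix this $N_0$. If a closed hypersurface lies in an open half-space of $\R^j$, rotating it about the boundary of the half-space embeds its product with $S^1$ in $\R^{j+1}$. Thus $N:=N_0\times\T^{n-4}$ embeds as a hypersurface in $\R^n$, and hence in $M$, with a collar $N\times(-3,3)$.

Let $\chi(s)=\exp(-s^2/(1-s^2))$ for $|s|<1$, and $\chi(s)=0$ otherwise. Let $\kappa$ be a smooth function equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Set
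\[\zeta(s)=-\frac{(\kappa(s)-\chi(s))(1-s^2)^2}{2s}.\]
The function $\zeta$ is smooth and supported in $(-2,2)$, and it satisfies
\[\zeta\chi'=\chi(1-\chi).\]
For a large integer $m$ and a flat metric $g_\T$ on $\T^{n-4}$, define
\[g=g_0+g_\T+m^2ds^2,\qquad\theta=\chi^m\theta_+,\qquad Z=\chi Z_0+\frac{\zeta}{m}\,\partial_s\]
on $N\times[-2,2]$. Extend $\theta$ and $Z$ to $M$ by zero, and extend $g$ arbitrarily.

We have $\theta(Z)=0$. On $N\times[-2,2]$,
\[\Lie_Z\theta_\pm=\pm\chi\theta_\pm,\qquad\Lie_Z\theta_0=\chi'ds,\qquad\Lie_Zds=\frac{\zeta'}m\,ds.\]
Consequently
\[\Lie_Z\theta=(\zeta\chi'\chi^{m-1}+\chi^{m+1})\,\theta_+=\theta\]
and
\[Q=(1-\chi)\theta_+^2+(1+\chi)\theta_-^2+g_\T+\big[\theta_0^2-\chi'\theta_0\,ds+(m^2-m\zeta')\,ds^2\big].\]
For large $m$ the bracket is positive definite in $(\theta_0,ds)$. On the rest of $M$ we have $Q=g$. So $Q\geq0$, and its nonzero null vectors are the nonzero multiples of $E_+$ at points with $s=0$. These satisfy $g(v,Z)=0$ and $|\theta(v)|=|v|$. By Proposition \ref{prop:contact}, $\Sigma_k$ is of restricted contact type for $0<k\neq1/2$.

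Consider a copy of $N_0$ of the form $N_0\times\{\mathrm{pt}\}\times\{0\}$. On it, $g$ and $\theta$ restrict to $g_0$ and $\theta_+$. Since $|\theta|\le1$ on $M$, the loops \eqref{eq:loops} and Lemma \ref{lemma:crit} give $c_u=c_0=1/2$.

The function $|\theta|$ attains its maximum along this copy. Hence the part of the zero section over it is an invariant submanifold of $\Sigma_{1/2}$ with $X_H=E_+$. The argument using \eqref{eq:unstable} shows that $\Sigma_{1/2}$ is not stable. \qed

\subsection{Manifolds of dimension three}

We prove (3). A ball contains no closed 3-manifold, so we shall remove a closed orbit of $Z_0$ from a quotient of $\mathbf{Sol}$.

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and choose linear coordinates $(x,y)$ on $\R^2$ in which $A=\operatorname{diag}(e^\tau,e^{-\tau})$, $\tau>0$. The forms $e^zdx$, $e^{-z}dy$ and $dz$ descend to the mapping torus
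\[N_0=(\T^2\times\R)/\big((q,z+\tau)\sim(Aq,z)\big).\]
Let $K=\{q=0\}$. It is classical that $N_0\setminus K$, the punctured torus bundle with monodromy $A$, is the complement of the figure-eight knot in $S^3$ \cite[Chapter 5]{BZ}. In particular, $N_0\setminus K$ embeds in $\R^3$ and hence in $M$.

Near $K$ we use the coordinates $a=e^zx$, $b=e^{-z}y$ and $z\in\R/\tau\Z$. In these coordinates,
\[\theta_+=da-a\,dz,\qquad\theta_-=db+b\,dz,\qquad Z_0=\partial_z+a\partial_a-b\partial_b.\]
Multiplying the linear coordinates $(x,y)$ by a large constant makes this chart valid on any prescribed bounded range of $(a,b)$. We make that choice last. Nothing else in the construction depends on it.

\medskip

\noindent{\it Step 1: making $K$ repelling.} Let $\beta:\R\to[0,1]$ be smooth, even, non-increasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $\nu,\delta\in(0,1]$ put
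\[f(a,b)=\tfrac32\,b\,\beta(b/\nu)\,\beta(\delta a),\qquad Z=Z_0+f\,\partial_b.\]
Then $\theta_+(Z)=0$, $\Lie_Z\theta_+=\theta_+$, $\Lie_Z\theta_0=0$ and
\[\Lie_Z\theta_-=(f_b-1)\theta_-+f_a\theta_++(f+af_a-bf_b)\theta_0.\]
Therefore $Q_0:=g_0-\frac12\Lie_Zg_0$ is given by
\[Q_0=(2-f_b)\theta_-^2+\theta_0^2-f_a\,\theta_+\theta_--(f+af_a-bf_b)\,\theta_-\theta_0.\]
For a constant $C$ depending only on $\beta$,
\[f_b\le\tfrac32,\qquad|f_a|\le C\nu\delta,\qquad|f+af_a-bf_b|\le C\nu.\]
Fix $\nu$ with $C\nu\le1/4$. Then, on all of $N_0$,
\begin{equation}\label{eq:Q0}
Q_0\geq\tfrac14(\theta_-^2+\theta_0^2)-\delta^2\theta_+^2.
\end{equation}

On the solid torus $U=\{a^2+b^2\le\nu^2\}$ we have $f=\frac32b$. Thus, independently of $\delta$,
\begin{equation}\label{eq:U}
Z=\partial_z+a\partial_a+\tfrac12b\partial_b,\qquad Q_0=\tfrac12\theta_-^2+\theta_0^2\qquad\text{on }U.
\end{equation}
The flow of $Z$ identifies $U\setminus K$ with $\partial U\times(-\infty,0]$ in such a way that $Z=\partial_s$. Since $\theta_+(Z)=0$ and $\Lie_Z\theta_+=\theta_+$, there is a 1-form $\vartheta$ on $\partial U$ with $\theta_+=e^s\vartheta$.

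\medskip

\noindent{\it Step 2: closing up the end.} All the changes in this step take place inside $U\setminus K$ and are independent of $\delta$. Take a metric $g_\partial$ on $\partial U$ for which $|\vartheta|\le1$, and let $g_1=g_\partial+ds^2$. Choose smooth functions $\kappa_1,\kappa_2:\R\to[0,1]$ such that:
\begin{itemize}
\item $\kappa_1=0$ for $s\le-4$ and $\kappa_1=1$ for $s\geq-3$;
\item $\kappa_2$ is non-increasing, equals $1$ for $s\le-2$, and is positive exactly for $s<-1$.
\end{itemize}
For $R\geq1$, let $g=\kappa_1g_0+R\kappa_2g_1$ on $U\setminus K$, and let $g=g_0$ outside $U$. At every point either $g\geq g_0$ or $g\geq g_1$, so $|\theta_+|_g\le1$. On $U\setminus K$,
\[Q=\kappa_1Q_0-\tfrac12\kappa_1'g_0+R\big(\kappa_2-\tfrac12\kappa_2'\big)g_1.\]
By \eqref{eq:U}, we may fix $R$ so large that $Q$ is positive definite for all $s<-1$.

Next choose a smooth function $\zeta$ with $\zeta'<1$ everywhere and
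\begin{gather*}
\zeta=1\ \text{ for }s\geq-5,\qquad\zeta>0\ \text{ for }s>-7,\\
\zeta=(s+7)^2\ \text{ near }s=-7,\qquad\zeta=0\ \text{ for }s\le-8.
\end{gather*}
On $(-7,\infty)$ let $\rho$ be the solution of $\zeta\rho'=\rho$ which equals $e^s$ for $s\geq-5$. Just to the right of $-7$ it is a constant multiple of $e^{-1/(s+7)}$, so it extends smoothly by zero.

On $U\setminus K$, replace $Z$ by $\zeta\partial_s$ and put $\theta=\rho\vartheta$. Outside $U$ put $\theta=\theta_+$. Nothing has changed for $s\geq-5$. We still have $\Lie_Z\theta=\theta$ and $|\theta|\le1$. For $s\le-5$ the form
\[Q=R\big(g_\partial+(1-\zeta')\,ds^2\big)\]
is positive definite.

Now $\theta$ and $Z$ have compact support in $N_0\setminus K$. Embed $N_0\setminus K$ in $M$ and extend $\theta$ and $Z$ by zero. Give $M$ a metric which agrees with $g$ on the compact set obtained from $N_0\setminus K$ by deleting $\{s<-9\}$. Outside this set $Q$ is the metric itself. Since $|\theta|\le1$ and $d\theta\not\equiv0$, Lemma \ref{lemma:crit} gives $0<c_u\le1/2$.

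\medskip

\noindent{\it Step 3: the contact form.} Extend $\kappa_1$ by $1$ on $N_0\setminus U$ and by $0$ on $M\setminus(N_0\setminus K)$. Define
\[F=-\kappa_1\,\theta_+(v)\,\theta_0(v)\qquad\text{on }T^*M.\]
By Lemma \ref{lemma:virial}, the form $\lambda=\xi-dP+\sigma\,dF$ satisfies
\[\lambda(X_H)=Q(v)+\sigma X_H(F).\]
We claim that $\sigma>0$ and then $\delta$ can be chosen so that this is positive whenever $0<|v|^2\le1-\ep$.

Over $N_0\setminus U$ and over $\{-1\le s\le0\}$, the system is the one on $\mathbf{Sol}$ and $F=F_0$. There $|w_+|\le\sqrt{1-\ep}\le1-\ep/2$, so \eqref{eq:F} gives
\begin{equation}\label{eq:Fbound}
X_H(F)\geq\tfrac\ep2\,w_+^2-2(w_-^2+w_0^2).
\end{equation}
We consider three regions.

First take the compact region $\{-4\le s\le0\}$, where all the data are independent of $\delta$. Write $v=r\hat v$ with $|\hat v|=1$. As $F$ is quadratic in $v$, its derivative $X_H(F)$ is the sum of a quadratic and a cubic form in $v$. So $X_H(F)/r^2$ extends continuously to the compact set of pairs $(r,\hat v)$ with $0\le r\le\sqrt{1-\ep}$. We have $Q(\hat v)\geq0$, with equality only if $s\geq-1$ and $\hat v=\pm E_+$. At such pairs $X_H(F)/r^2\geq\ep/2$, by \eqref{eq:Fbound}. By compactness,
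\[Q(\hat v)+\sigma X_H(F)/r^2>0\]
for all these pairs and all sufficiently small $\sigma>0$. Fix such a $\sigma<1/8$.

Over $N_0\setminus U$, inequalities \eqref{eq:Q0} and \eqref{eq:Fbound} give
\[\lambda(X_H)\geq\big(\tfrac14-2\sigma\big)(w_-^2+w_0^2)+\big(\tfrac{\sigma\ep}2-\delta^2\big)w_+^2.\]
This is positive for $v\ne0$ once we fix $\delta$ with $\delta^2<\sigma\ep/2$. We then scale $(x,y)$ so that the chart around $K$ contains the support of $f$.

Over the rest of $M$, the function $F$ vanishes and $Q$ is positive definite. This proves the claim.

Thus the primitive $\lambda$ of $d\xi$ is positive on $X_H$ along $\Sigma_k$ for all $0<k\le(1-\ep)/2$. Since $c_u\le1/2$, this range contains $(0,(1-\ep)c_u]$. \qed

\begin{Remark}{\rm
The restriction $k\le(1-\ep)c_u$ comes from the term $-\delta^2\theta_+^2$ in \eqref{eq:Q0}. We absorb it with the term $(1-w_+)w_+^2$ in \eqref{eq:F}, which degenerates at the critical energy. In dimension at least four there is room to embed a closed algebraic model, and no such loss occurs.}
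\end{Remark}

\end{document}
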